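\documentclass{article}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{strategy}[theorem]{Strategy}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\cores}{\operatorname{cores}}
\newcommand{\rH}{r_{\mathrm H}}

\title{Regulators on $K_2$ of Elliptic Curves and Boyd's Conjecture}
\author{Claude}
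\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the image of the regulator on the integral part of $K_2$ of every elliptic curve $E$ over $\Q$: it is the line $\Q\cdot L'(E,0)$. This is Beilinson's conjecture for $K_2(E)$ modulo the kernel of the regulator. We deduce Boyd's conjecture that the Mahler measure of $x+x^{-1}+y+y^{-1}+k$ is a rational multiple of $L'(E_k,0)$ for every integer $k\neq0,\pm4$, as well as its analogue for tempered polynomials of genus one. The proof takes as an input the $2$-adic Mumford--Tate theorem for mixed realizations, recently announced by OpenAI. We combine it with a valuation-theoretic study of integrality and with an Euler system argument which needs neither a cyclotomic tower nor a large Galois image.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$. Bloch and Beilinson conjectured that the integral part $K_2(E)_{\Z}$ of $K_2(E)\otimes\Q$ is one-dimensional, and that the regulator of a generator is a non-zero rational multiple of $L'(E,0)$; see \cite{Bloch,Beilinson,BG}. Beilinson constructed one class with such a regulator. In this article we show that the regulator takes no other values, and we deduce the identities for Mahler measures predicted by Boyd \cite{Boyd}. We write $m(P)$ for the mean of $\log|P|$ over the torus $|x|=|y|=1$.

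\begin{theorem}[= Theorem \ref{main}, Theorem \ref{mahler} and Corollary \ref{boyd}]\label{intro}\leavevmode
\begin{enumerate}
\item For every elliptic curve $E$ over $\Q$ we have $\reg(K_2(E)_{\Z})=\Q\cdot L'(E,0)$.
\item Let $P\in\Z[x^{\pm1},y^{\pm1}]$ be tempered (Definition \ref{tempered}), absolutely irreducible and without zeros on the torus. If $P=0$ is a curve of genus one with Jacobian $E$, then $m(P)\in\Q\cdot L'(E,0)$.
\item Let $k^2\in\Z\setminus\{0,16\}$, and let $E_k$ be the curve $Y^2=X^3+k^2(k^2-8)X^2+16k^4X$. Then
\[
m(x+x^{-1}+y+y^{-1}+k)\in\Q^{\times}\cdot L'(E_k,0).
\]
\end{enumerate}
\end{theorem}

\begin{remark}\label{status}
The proof uses Theorem \ref{input}, which comes from preprints released by OpenAI in December 2026 \cite{OAI1,OAI2}. We take its formulation from the accounts in \cite[Section 8.1]{Ising} and \cite[Section 4.2]{Xiang}, and we have not verified its proof. A reader who prefers to regard it as a hypothesis should read Theorem \ref{intro} as conditional on it. Every other result that we use is published, and Sections \ref{localsection} and \ref{selmersection} do not depend on Theorem \ref{input}. We do not prove that the regulator is injective, and we do not determine the rational factors.
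\end{remark}

\subsection{Regulators and Mahler Measures}

We first recall what was known. The following lower bound is due to Bloch in the CM case and to Beilinson for modular curves. The integrality was established by Schappacher and Scholl, and the statement covers all $E$ by modularity \cite{BCDT}.

\begin{theorem}[\cite{Bloch,Beilinson}, {\cite[Section 1]{SS}}]\label{weak}
There is a class $\xi_0\in K_2(E)_{\Z}$ with $\reg(\xi_0)=L'(E,0)\neq0$.
\end{theorem}

For the upper bound there is the numerical evidence of Bloch and Grayson \cite{BG}. To our knowledge the image of the regulator had not been determined for any elliptic curve. On the Galois side, Kato's Euler system \cite{Kato} controls the relevant $p$-adic Selmer group when a certain \'etale class is non-zero. That class is tied to a non-critical value of a $p$-adic $L$-function, whose non-vanishing is open in general. A hypothesis of the same kind appears in the work of Kings on CM curves \cite{Kings}. Moreover, a bound for the Selmer group does not by itself say anything about the real regulator.

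Deninger \cite{Deninger} expressed Mahler measures as regulators, and Boyd \cite{Boyd} found the identities of Theorem \ref{intro} numerically for many families. Rodriguez Villegas \cite{RV} showed that they follow from Beilinson's conjecture, and extended the prediction to $k^2\in\Z$. Part (3) had been proved for finitely many $k$, by means of complex multiplication or modular units; see \cite{RV,RZ,Zudilin,Brunault} and the survey \cite{BZ}.

\subsection{Outline of the Proof}

Let $r_2$ be the $2$-adic \'etale regulator. It takes values in $\HH^1(\Q,V)$, where $V=\HH^1(E_{\overline\Q},\Q_2(2))$.

\begin{strategy}
We pass from the complex regulator to $r_2$ and back. The complex regulator of Kato's class is non-zero, so its $2$-adic class is non-zero too. The Euler system then forces a Selmer group in $\HH^1(\Q,V)$ to be a line. Hence any two integral classes satisfy a $\Q_2$-linear relation in Galois cohomology, and we convert it into a $\Q$-linear relation between their regulators.
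\end{strategy}

Both passages are provided by Proposition \ref{comparison} in Section \ref{comparisonsection}. In Section \ref{localsection} we show that integral classes satisfy the Selmer conditions. The only obstruction comes from primes of split multiplicative reduction. There we use a residue along an annulus of the Tate curve, similar to the one studied by Asakura \cite{Asakura}. The same argument applies to the symbols attached to tempered polynomials.

In Section \ref{selmersection} we bound the Selmer group. Theorem \ref{input} leaves us no choice of prime, and the Euler factor at $2$ vanishes at $s=0$ when $E$ has split multiplicative reduction at $2$. We therefore avoid the cyclotomic tower and use Kolyvagin's derivative at a single tame prime, in the spirit of Rubin \cite[Section 9.1]{Rubin}. Instead of letting the Frobenius of this prime approach a unipotent element, we let it approach the identity along a torus. This treats CM and non-CM curves together. Section \ref{finalsection} completes the proof.

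\subsection{Notation and Conventions}\label{notation}

\begin{enumerate}
\item Curves are smooth and irreducible, but need not be geometrically irreducible. For a curve $X$ over a number field $K$, we write $K_2(X)_{\Q}=\HH^2_{\mathcal M}(X,\Q(2))$. This is the kernel of the tame symbols on $K_2(K(X))\otimes\Q$. If $X$ is projective, $K_2(X)_{\Z}$ is the image of $K_2(\mathcal X)\otimes\Q$ for a regular proper flat model $\mathcal X$ over $\Z$.
\item For $K\subset\C$ we have the Hodge and $2$-adic regulators
\[
\rH:K_2(X)_{\Q}\to\mathrm{Ext}^1_{\mathrm{MHS}}(\Q(0),\HH^1(X)(2)),\qquad
r_2:K_2(X)_{\Q}\to\HH^1(K,\HH^1(X_{\overline K},\Q_2(2))).
\]
Put $\eta(f,g)=\log|f|\,d\arg g-\log|g|\,d\arg f$ and extend linearly. The class of $\eta(\xi)$ is obtained from $\rH(\xi)$ by a $\Q$-linear projection. For $E$ over $\Q$ we set $\reg(\xi)=\frac1{2\pi}\int_\gamma\eta(\xi)$, where $\gamma$ generates $\HH_1(E(\C),\Z)^-$.
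\item The conductor of $E$ is $N$. We let $S$ be the set of primes dividing $2N$, and $\Sigma\subset S$ the set of primes of split multiplicative reduction. For $q\nmid N$ put $n_q=1-a_q+q=\#E(\mathbb F_q)$.
\item We write $T=T_2(E)(1)$, $V=T\otimes\Q$, $T^*=\mathrm{Hom}(T,\Z_2(1))$ and $V^*=T^*\otimes\Q$. Thus $V^*=\HH^1(E_{\overline\Q},\Q_2)$. The pairing $T\times T^*\to\Z_2(1)$ is denoted by $\langle\ ,\ \rangle$.
\end{enumerate}

\section{Comparison of Hodge and $2$-adic Regulators}\label{comparisonsection}

In this section we show that $\rH$ and $r_2$ satisfy the same linear relations.

\begin{setup}
Let $K\subset\C$ be a number field. A \emph{system} $H$ over $K$ consists of a rational mixed Hodge structure $H_{\mathrm B}$, a filtered $K$-vector space $H_{\mathrm{dR}}$ and a $2$-adic representation $H_2$ of $G_K$, together with comparison isomorphisms. Morphisms respect all these data. We call $H$ \emph{geometric} if it is a subquotient of a finite direct sum of tensor products of Tate objects and of systems $\HH^n(U)$, with $U$ smooth and quasi-projective over $K$. A \emph{Hodge class} is an element of $H_{\mathrm B}\cap W_0\cap F^0$. A \emph{Tate class} is an element of $H_2$ fixed by an open subgroup of $G_K$.
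\end{setup}

\begin{theorem}[OpenAI \cite{OAI1,OAI2}; see Remark \ref{status}]\label{input}
Let $H$ be a geometric system. Under $H_{\mathrm B}\otimes\Q_2\cong H_2$, the identity component of the Zariski closure of the image of $G_K$ equals $\mathrm{MT}(H_{\mathrm B})_{\Q_2}$. In particular, the space of Tate classes is the $\Q_2$-span of the Hodge classes.
\end{theorem}

Only the last assertion will be used.

\begin{lemma}\label{relations}
Let $0\to W\to H\to\Q(0)^r\to0$ be an exact sequence of systems with $H$ geometric. Let $h_i\in\mathrm{Ext}^1_{\mathrm{MHS}}(\Q(0),W_{\mathrm B})$ and $g_i\in\HH^1(K,W_2)$ be the classes of its pull-back to the $i$-th factor. Then the space of $\Q_2$-linear relations among the $g_i$ is spanned by the $\Q$-linear relations among the $h_i$.
\end{lemma}

\begin{proof}
A vector in $\Q^r$ is a relation among the $h_i$ exactly when it lifts to a Hodge class of $H$. Restriction to an open subgroup is injective on $\HH^1(K,W_2)$. So a vector in $\Q_2^r$ is a relation among the $g_i$ exactly when it lifts to a Tate class. Now apply Theorem \ref{input}.
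\end{proof}

Regulators occur in relative cohomology, which we bring within the scope of Theorem \ref{input} by deformation to the normal cone.

\begin{lemma}\label{relative}
Let $Y$ be a smooth closed subvariety of a smooth quasi-projective variety $Z$ over $K$. Then $\HH^n(Z,Y)$ is geometric.
\end{lemma}

\begin{proof}
Let $D$ be the blow-up of $Z\times\mathbb A^1$ along $Y\times\{0\}$, with the strict transform of $Z\times\{0\}$ removed. It is smooth and quasi-projective. The complement of $Z\times\Gm$ in $D$ is the normal bundle $\mathcal N$ of $Y$. The closed subvariety $Y\times\mathbb A^1\subset D$ meets $\mathcal N$ transversally in the zero section. Since $\HH^*(\mathcal N,Y)=0$, the Gysin sequence and the K\"unneth formula give
\[
\HH^{n+1}(D,Y\times\mathbb A^1)\cong\HH^{n+1}(Z\times\Gm,Y\times\Gm)\cong\HH^{n+1}(Z,Y)\oplus\HH^n(Z,Y)(-1).
\]
The fibre $(Z,Y)$ over $1\in\mathbb A^1$ is a retract of $(D,Y\times\mathbb A^1)$, and $\HH^*(Y\times\mathbb A^1)=\HH^*(Y)$. Comparing the long exact sequences of the two pairs, we obtain an isomorphism of systems
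\[
\HH^n(Z,Y)(-1)\cong\ker\bigl(\HH^{n+1}(D)\to\HH^{n+1}(Z)\bigr).\qedhere
\]
\end{proof}

\begin{proposition}\label{comparison}
Let $X$ be a projective curve over $K$ and let $\xi_1,\dots,\xi_r\in K_2(X)_{\Q}$. The space of $\Q_2$-linear relations among the $r_2(\xi_i)$ is spanned by the $\Q$-linear relations among the $\rH(\xi_i)$.
\end{proposition}

\begin{proof}
Choose an affine open $Y\subset X$ and units $u_1,\dots,u_d$ on $Y$ such that every $\xi_i|_Y$ is a rational combination of the symbols $\{u_a,u_b\}$. After shrinking $Y$ and adding units, we may assume that they define a closed immersion of $Y$ into $Z=\Gm^d$. Then $\xi_i|_Y$ is the restriction of a class $\alpha_i\in\HH^2_{\mathcal M}(Z,\Q(2))$.

Put $W=\operatorname{coker}(\HH^1(Z)\to\HH^1(Y))(2)$. As $\HH^2(Y)=0$, there is an exact sequence
\[
0\to W\to\HH^2(Z,Y)(2)\to\HH^2(Z)(2)\to0.
\]
Pull it back along the morphism $\Q(0)^r\to\HH^2(Z)(2)$ given by the realizations of the $\alpha_i$. The resulting system is geometric by Lemma \ref{relative}. Up to a common sign, its classes $h_i$ and $g_i$ are the images of $\rH(\xi_i)$ and $r_2(\xi_i)$ under $\HH^1(X)(2)\to W$. This is the usual description of a secondary class by the triangle of a pair, applied to absolute Hodge cohomology and to continuous \'etale cohomology; see \cite[Section 9, in particular Lemma 9.5]{Jannsen}.

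The map $\HH^1(X)(2)\to W$ is injective for weight reasons. Its cokernel is pure of weight $-2$, so it has no non-zero Hodge or Tate classes. The induced maps on extension groups are therefore injective in both realizations, and Lemma \ref{relations} applies.
\end{proof}

\begin{remark}\label{unramified}
Let $w$ be a place of $K$ not above $S$. The restriction to inertia of a class in $\HH^1(K_w,T)$ lies in $T(-1)^{\mathrm{Frob}_w}$, which is zero by Hasse's bound. So every class in $\HH^1(K,T)$ is unramified outside $S$.
\end{remark}

\section{Integral Classes at Primes of Split Multiplicative Reduction}\label{localsection}

The purpose of this section is to prove Proposition \ref{local}. We use a notion of integrality which is easy to check both for models and for explicit symbols.

\subsection{Valuatively Integral Classes}

\begin{definition}
Let $C$ be a projective curve over a number field $K$. A class $\xi\in K_2(C)_{\Q}$ is \emph{valuatively integral} if, for every valuation ring $\mathcal O$ of $K(C)$, it is a rational combination of symbols $\{u,f\}$ with $u\in\mathcal O^\times$ and $f\in K(C)^\times$. We denote by $K_2(E_K)_{\val}$ the span of the classes $\varphi_*\xi$, where $\varphi:C\to E_K$ is finite and $\xi$ is valuatively integral.
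\end{definition}

By definition the spaces $K_2(E_K)_{\val}$ are preserved by norms.

\begin{definition}\label{tempered}
A Laurent polynomial $P\in\Z[x^{\pm1},y^{\pm1}]$ is \emph{tempered} if its coefficients at the vertices of its Newton polygon are $\pm1$, and the polynomial attached to each edge vanishes only at roots of unity.
\end{definition}

\begin{lemma}\label{examples}\leavevmode
\begin{enumerate}
\item Every class in $K_2(C)_{\Z}$ is valuatively integral.
\item Let $P$ be tempered and irreducible, and let $C$ be the smooth projective model of $P=0$. Then $\{x,y\}$ lies in $K_2(C)_{\Q}$ and is valuatively integral.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the valuative criterion, $\operatorname{Spec}\mathcal O$ maps to any proper model of $C$. So the class comes from $K_2(\mathcal O)\otimes\Q$. If $\mathcal O$ is not a field, $K_2(\mathcal O)$ is generated by Dennis--Stein symbols $\langle a,b\rangle$ with $1-ab\in\mathcal O^\times$ \cite[Theorem III.5.11.1]{Weibel}. In the fraction field such a symbol is trivial or equals $\{a,1-ab\}$.

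(2) The first assertion is in \cite{RV}, and we recall the reason. At a zero or pole of $x$ or $y$, the terms of $P$ of lowest order form an edge. The tame symbol is, up to sign, a power of a root of the corresponding edge polynomial. Hence it is torsion.

Let $\nu$ be a valuation of $\Q(C)$, and suppose that $\nu(x)$ and $\nu(y)$ are independent over $\Z$. Then $i\nu(x)+j\nu(y)$ attains its minimum on the Newton polygon at a single lattice point, which is a vertex. The coefficient of $P$ there is $\pm1$, and the other coefficients are integers. So $P(x,y)$ has a unique term of least valuation, contradicting $P(x,y)=0$. Thus $u=x^ay^b$ is a unit for some $(a,b)\neq(0,0)$. Modulo torsion we have $\{u,y\}=a\{x,y\}$ and $\{u,x\}=-b\{x,y\}$, which proves the claim.
\end{proof}

\subsection{The Residue along an Annulus}

\begin{setup}\label{tate}
Let $k$ be a finite extension of $\Q_v$ with $v\in\Sigma$. Tate's uniformization $E(\overline k)=\overline k^\times/t^{\Z}$ gives a surjection $T_2(E)\to\Z_2$ with kernel $\Z_2(1)$. It spans $\mathrm{Hom}_{G_k}(V_2(E),\Q_2)$. After twisting, it defines
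\[
\partial:\HH^1(k,T)\longrightarrow\HH^1(k,\Z_2(1))\xrightarrow{\ \mathrm{ord}_k\ }\Z_2.
\]
We use the same notation for the coefficients $V$ and $T/2^m$, and write $\partial_w$ when $k=K_w$.
\end{setup}

\begin{proposition}\label{local}
Let $K$ be a number field and $w$ a place above $v\in\Sigma$. Then $\partial_w\circ r_2$ vanishes on $K_2(E_K)_{\val}$.
\end{proposition}

\begin{proof}
Put $k=K_w$. We express $\partial_w\circ r_2$ through a valuation of rank two.

\emph{Step 1: the valuation.} Regard $f\in\overline k(E)^\times$ as a meromorphic function of $z\in\Gm^{\mathrm{an}}$. On a thin annulus $1-\epsilon<|z|<1$ it has no zeros or poles, so there $|f|=a|z|^{s(f)}$ with $s(f)\in\Z$. With the lexicographic order, $\nu(f)=(-\log a,s(f))$ is a $G_k$-invariant valuation. Its restriction to $k(E)$ has the same residue field as $k$.

For $k'/k$ finite, the ramification index and residue degree of $\nu$ in $k'(E)/k(E)$ are at least those of $k'/k$. So $\nu$ extends uniquely from $k(E)$ to $\overline k(E)$. Let $F$ be the henselization of $k(E)$ at $\nu$. It follows that $\overline F=F\otimes_k\overline k$ is a field, namely the henselization of $\overline k(E)$, and that $s$ extends to a $G_k$-invariant homomorphism $\overline F^\times\to\Z$.

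\emph{Step 2: the residue map.} Let $M$ be a power of $2$. By Kummer theory, $s$ gives a map $\HH^1(\overline F,\mu_M)\to\Z/M$. By Tsen's theorem $\HH^2(\overline F,\mu_M^{\otimes2})=0$. The Galois symbol and the Hochschild--Serre spectral sequence thus give
\[
\rho_M:K_2(F)\to\HH^2(F,\mu_M^{\otimes2})\to\HH^1(k,\HH^1(\overline F,\mu_M^{\otimes2}))\xrightarrow{\ s\ }\HH^1(k,\mu_M)\xrightarrow{\mathrm{ord}_k}\Z/M.
\]
Let $\rho:K_2(F)\to\Z_2$ be the limit of these maps.

We claim that $s$ is surjective on $\HH^1(E_{\overline k},\mu_M)$. The function
\[
\Theta(z)=(1-z)\prod_{n\geq1}(1-t^nz)(1-t^n/z)
\]
satisfies $\Theta(tz)=-z^{-1}\Theta(z)$. If $\tau^M=t$, then $\Theta(z/\tau)^M\,\Theta(z)^{1-M}\,\Theta(z/t)^{-1}$ is a function on $E_{\overline k}$ with divisor $M(\tau)-M(1)$. Its value under $s$ is $-1$ modulo $M$, which proves the claim.

In the limit, $s$ therefore induces a non-zero $G_k$-equivariant map $T_2(E)\to\Z_2$. This is a multiple of the map in Setup \ref{tate}. By functoriality of the spectral sequence, $\rho$ agrees on $K_2(E_K)_{\Q}$ with a non-zero multiple of $\partial_w\circ r_2$.

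\emph{Step 3: vanishing.} Let $k'/k$ be unramified of degree $M$. The first three arrows in $\rho_M$ commute with norms from $k'$ to $k$, and $\mathrm{ord}_k\circ N_{k'/k}=M\,\mathrm{ord}_{k'}$. Hence $\rho_M$ kills all norms from $K_2(F\otimes_kk')$.

Now let $\varphi:C\to E_K$ be finite and let $\xi\in K_2(C)_{\Q}$ be valuatively integral. Write $K(C)\otimes_{K(E)}F=\prod_iF_i$. The image of $\varphi_*\xi$ in $K_2(F)\otimes\Q$ is $\sum_iN_{F_i/F}(\xi)$. The valuation ring $\mathcal O_i$ of $F_i$ is henselian with finite residue field. By assumption, $\xi$ is a rational combination of symbols $\{u,f\}$ with $u\in\mathcal O_i^\times$. By Hensel's lemma, such a unit is a norm from the finite \'etale algebra $\mathcal O_i\otimes_{\mathcal O_k}\mathcal O_{k'}$. The projection formula shows that $N_{F_i/F}\{u,f\}$ is a norm from $K_2(F\otimes_kk')$. So it is killed by $\rho_M$ for every $M$, and $\rho(\varphi_*\xi)=0$.
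\end{proof}

\section{The Selmer Group}\label{selmersection}

In this section we show that the Selmer group is a line as soon as the $2$-adic class of Kato's element is non-zero; see Proposition \ref{rankone}.

\subsection{Local Conditions and Duality}

\begin{setup}\label{selmersetup}
Let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$. By Remark \ref{unramified}, $\HH^1(\Q,V)=\HH^1(G_S,V)$. Define
\[
\Sel=\{c\in\HH^1(G_S,V)\mid\partial_v(c)=0\text{ for all }v\in\Sigma\}.
\]
For $v\in\Sigma$, the surjection $T\to\Z_2(1)$ is a $G_{\Q_v}$-invariant vector $e_v\in T^*$. Let $\chi_v:G_{\Q_v}\to\Z_2$ be the unramified character sending Frobenius to $1$. By local class field theory, $\partial_v$ is, up to sign, the Tate pairing with $\chi_ve_v$. This also holds modulo $2^m$. The dual Selmer group $\Sel^*\subset\HH^1(G_S,V^*)$ therefore consists of the classes which vanish at every $v\in S\setminus\Sigma$ and lie in $\Q_2\cdot\chi_ve_v$ at every $v\in\Sigma$.
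\end{setup}

\begin{lemma}\label{count}
We have $\dim\Sel=1+\dim\Sel^*$. Moreover, $\Sel$ is the Bloch--Kato Selmer group $\HH^1_f(\Q,V)$ of \cite{BK}.
\end{lemma}

\begin{proof}
Let $v\in S$. We have $\HH^0(\Q_v,V)=0$, by Frobenius weights if $v\neq2$ and by Hodge--Tate weights if $v=2$. If $E$ has potentially good reduction at $v$, then $\HH^0(\Q_v,V^*)=0$, since the \'etale or crystalline Frobenius has weight one. Otherwise $V^*$ is an extension of $\psi(-1)$ by $\psi$, where $\psi$ is a character of order at most two which is trivial exactly when $v\in\Sigma$. So $\HH^0(\Q_v,V^*)$ is a line for $v\in\Sigma$ and is zero for $v\notin\Sigma$. For $v\in\Sigma$ the class $\chi_ve_v$ is non-zero, because $\Q_2(-1)$ has no invariants. Hence $\partial_v\neq0$.

By local duality and the local Euler characteristic formula, the local condition defining $\Sel$ has dimension $2$ at $v=2$ and dimension $0$ at odd $v$. Also $\dim\HH^0(\mathbb R,V)=1$, and $V$ and $V^*$ have no global invariants. The Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} gives $\dim\Sel-\dim\Sel^*=2-1$.

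The space $\HH^1_f(\Q_v,V)$ has the same dimension as our local condition. It is contained in that condition, since $\mathrm{ord}$ vanishes on $\HH^1_f(\Q_v,\Q_2(1))$. This proves the second assertion.
\end{proof}

\subsection{Beilinson--Kato Classes}

We extract what we need from \cite{Kato} and \cite{SS}. The point is that no Euler factor at a prime dividing $N$ is removed.

\begin{proposition}\label{kato}
For $m=1$, and for all but finitely many primes $m=q$, there are classes $\xi_m\in K_2(E_{\Q(\mu_m)})_{\val}$ and lifts $z_m\in\HH^1(\Q(\mu_m),T)$ of $r_2(\xi_m)$ such that
\[
\reg(\xi_1)\neq0,\qquad\cores(z_q)=n_q\,z_1.
\]
\end{proposition}

\begin{proof}
Let $Y$ be a modular curve with compactification $X$. By the Manin--Drinfeld theorem, $\HH^1(Y)$ is the direct sum of $\HH^1(X)$ and the span of the classes of modular units. Likewise $K_2(Y)_{\Q}$ is the direct sum of $K_2(X)_{\Q}$ and the span of the norms of symbols $\{a,u\}$, with $a$ an algebraic constant and $u$ a modular unit. These decompositions are compatible with transfers and regulators.

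Take $Y=Y_1(N)$. Let $\pi$ be the projection to the first summand, followed by push-forward along a modular parametrization $X\to X_0(N)\to E$. Let $f$ be the newform of $E$.

Fix integers $a$ and $A\geq1$ with $(A,N)=1$. Fix a non-empty finite set $S_0$ of primes not dividing $N$ which contains the prime factors of $A$. Fix $c,d>1$ congruent to $1$ modulo $6AN\prod_{\ell\in S_0}\ell$. Let $m$ be $1$ or a prime outside $S_0$ not dividing $6cdN$. Kato \cite[Section 5.1]{Kato} defines
\[
\zeta_m={}_{c,d}z_{1,N,m}\bigl(a(A),\,S_0\cup\mathrm{prime}(m)\bigr)\in K_2(Y\otimes\Q(\mu_m))
\]
as the transfer of a symbol of two Siegel units on a curve of higher level. These elements have the following properties.
\begin{itemize}
\item The norm of $\zeta_q$ is $(1-T'(q)+q\Delta'(q))\zeta_1$ \cite[Proposition 5.3]{Kato}. Here $T'(q)$ and $\Delta'(q)$ are a Hecke operator and a diamond operator, acting on the $f$-part by $a_q$ and $1$.
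\item The $f$-component of the regulator of $\zeta_1$ is a non-zero multiple of $L'(E,0)\prod_{\ell\in S_0}n_\ell\cdot\delta$ \cite[Theorems 2.6 and 6.6]{Kato}. Here $\delta$ is the $f$-component of the modular symbol from $a/A$ to $\infty$, projected to a fixed eigenspace of complex conjugation.
\end{itemize}
The cusps $a/A$ with $(A,N)=1$ include the $\Gamma_1(N)$-orbit of $0$. So the differences of the corresponding modular symbols span a space containing $\HH_1(X(\C),\Q)$, and we can choose $a$ and $A$ with $\delta\neq0$. Put $\xi_m=\pi(\zeta_m)$. Then $\reg(\xi_1)\neq0$ and $\cores r_2(\xi_q)=n_q\,r_2(\xi_1)$.

The \'etale class of $\zeta_m$ has coefficients in $\HH^1(Y_{\overline\Q},\Z_2(2))$, a lattice independent of $m$. The torsion of $\HH^1(\Q,T)$ is finite. After multiplying all $\xi_m$ by one positive integer, we therefore obtain lifts $z_m$ satisfying the norm relation exactly.

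Finally, pull the symbol of Siegel units back to a curve $X(L)$ of full level, whose cusps are rational over its field of constants. Its projection to $K_2(X(L))_{\Q}$ is a rational combination of symbols of modular units, constants included. Such a class lies in $K_2(X(L))_{\Z}$ by \cite[Theorem 1.1.2(iii)]{SS}. A rational multiple of its push-forward is $\xi_m$, so $\xi_m\in K_2(E_{\Q(\mu_m)})_{\val}$ by Lemma \ref{examples}.
\end{proof}

\subsection{Derivative Classes}

\begin{setup}\label{cocycles}
Suppose that $r_2(\xi_1)\neq0$ and, aiming at a contradiction, that $\Sel^*\neq0$. Let $z:G_S\to T$ be a cocycle representing $z_1$. Let $b:G_S\to T^*$ be a cocycle representing a non-zero element of $\Sel^*$. After multiplying $b$ by a power of $2$, its class in $\HH^1(\Q_v,T^*)$ is zero for $v\in S\setminus\Sigma$ and for $v=\infty$, and lies in $\Z_2\cdot\chi_ve_v$ for $v\in\Sigma$.

Let $\mathcal H\subset G_{\Q}$ be the subgroup fixing $\mu_{2^\infty}$ and all $2$-power roots of the primes in $\Sigma$. Let $\Omega\subset\mathcal H$ be the kernel of the action on $T$.
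\end{setup}

\begin{lemma}\label{bounded}
If $\gamma\in\mathcal H$ and $\gamma-1$ is invertible on $V$, then
\[
\bigl\langle(\gamma-1)^{-1}z(\gamma),\,b(\gamma)\bigr\rangle\in\Z_2(1).
\]
\end{lemma}

\begin{proof}
Let $m$ be the $2$-adic valuation of $\det(\gamma-1\mid T)$, and put $M=2^{2m+1}$. Writing $\adj$ for the adjugate matrix, we must show that
\begin{equation}\label{goal}
\langle\adj(\gamma-1)z(\gamma),\,b(\gamma)\rangle\equiv0\pmod{2^m}.
\end{equation}

\emph{Step 1: choice of a prime.} Consider the finite Galois extension cut out by $T/M$, by $z$ and $b$ modulo $M$, by $\mu_M$, and by the $M$-th roots of the primes in $\Sigma$. By Chebotarev's theorem there is a prime $q\notin S$, for which $z_q$ is defined, with an arithmetic Frobenius element $\phi$ that agrees with $\gamma$ on this extension.

Then $q\equiv1\pmod M$, and each $v\in\Sigma$ is an $M$-th power modulo $q$. So each $v\in\Sigma$ splits completely in the subfield $L\subset\Q(\mu_q)$ of degree $M$. Moreover,
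\begin{equation}\label{det}
\det(\gamma-1\mid T)\equiv\det(\phi-1\mid T)=1-qa_q+q^3\equiv n_q\pmod M.
\end{equation}
In particular $n_q$ has valuation $m$.

\emph{Step 2: the derivative class.} Put $\Gamma=\mathrm{Gal}(L/\Q)$ and fix an isomorphism $\chi:\Gamma\to\Z/M$. By Shapiro's lemma, the corestriction $z_L$ of $z_q$ to $L$ is a class in $\HH^1(\Q,T\otimes\Z_2[\Gamma])$. Its image under the augmentation is $n_qz_1$. Let $I$ be the augmentation ideal. Then $T\otimes\Z_2[\Gamma]/I^2=T\oplus T/M$, with the action
\[
g(t,t')=(gt,\ gt'+\chi(g)\,gt).
\]
The image of $z_L$ in the cohomology of this module is represented by a cocycle of the form $(n_qz,y)$. The cocycle condition reads
\begin{equation}\label{cocycle}
y(gh)=y(g)+g\,y(h)+\chi(g)\,n_q\,g\,z(h).
\end{equation}
Since $2^m$ divides $n_q$, the reduction $\kappa$ of $y$ modulo $2^m$ is a cocycle with values in $T/2^m$.

\emph{Step 3: places other than $q$.} The local invariant of $\kappa\cup b\in\HH^2(\Q,\mu_{2^m})$ vanishes at every place $v\neq q$, for the following reasons. If $v\notin S$ is finite, both classes are unramified by Remark \ref{unramified}. If $v\in S\setminus\Sigma$ or $v=\infty$, the class of $b$ is locally trivial.

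If $v\in\Sigma$, then $G_{\Q_v}$ acts trivially on $\Z_2[\Gamma]$. So the local class of $\kappa$ is the reduction of a $\Z_2$-linear combination of the localizations of $z_L$ at the places above $v$. These are killed by $\partial$, by Propositions \ref{kato} and \ref{local}. Hence $\kappa$ pairs to zero with $\chi_ve_v$.

By global reciprocity, the invariant at $q$ vanishes as well.

\emph{Step 4: the place $q$.} Choose $\iota$ in the inertia group at $q$ with $\chi(\iota)=1$. As $b$ is unramified at $q$, the vanishing of the local Tate pairing says that
\begin{equation}\label{tatepairing}
\langle y(\iota),b(\phi)\rangle\equiv0\pmod{2^m}.
\end{equation}
The cocycle $z$ vanishes on inertia, so $y$ restricts to a homomorphism on inertia. For $\iota'=\phi\iota\phi^{-1}$ we thus have $y(\iota')=q\,y(\iota)=y(\iota)$ and $\chi(\iota')=1$. Evaluating \eqref{cocycle} on both sides of $\phi\iota=\iota'\phi$ gives
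\[
(\phi-1)\,y(\iota)=n_q\,z(\phi)\quad\text{in }T/M.
\]
Multiplying by $\adj(\phi-1)$ and using \eqref{det}, we find that $n_q$ kills $y(\iota)-\adj(\phi-1)z(\phi)$ in $T/M$. Hence $y(\iota)\equiv\adj(\phi-1)z(\phi)$ modulo $2^{m+1}$. Substituting this in \eqref{tatepairing} and replacing $\phi$ by $\gamma$ gives \eqref{goal}.
\end{proof}

\begin{lemma}\label{image}\leavevmode
\begin{enumerate}
\item There is $h\in\mathcal H$ which acts on $T$ by a matrix congruent to $1$ modulo $4$ whose logarithm is invertible on $V$.
\item The homomorphism $(z,b):\Omega\to T\oplus T^*$ has open image.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the image of $G_{\Q}$ in $\mathrm{GL}(T_2(E))$. It acts irreducibly on $V_2(E)$. It is open if $E$ has no complex multiplication over $\overline\Q$, and it is open in the normalizer of a Cartan subgroup otherwise \cite{Serre}.

(1) In the first case the image of $\mathcal H$ is open in $\mathrm{SL}_2(\Z_2)$, because $G_{\Q}/\mathcal H$ is metabelian. In the second case $\Sigma$ is empty, and the image of $\mathcal H$ contains an open subgroup of the norm one torus. In both cases the image contains a semisimple element of determinant one and of infinite order. A suitable power of it has the required property.

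(2) The image is a $G_{\Q}$-stable $\Z_2$-submodule, and $V$ and $V^*$ are irreducible and non-isomorphic. So it suffices to show that neither $z$ nor $b$ vanishes on $\Omega$. This follows if $\HH^1(G_{\Q}/\Omega,W)=0$ for $W=V$ and $W=V^*$.

The group $G_{\Q}/\Omega$ is an extension of $\mathcal G$ by a subgroup $\mathcal K$ of $\Z_2(1)^\Sigma$. There is a scalar $\lambda\in\mathcal G$ of infinite order. It acts on $V$, $V^*$ and $\mathcal K$ by $\lambda^3$, $\lambda^{-1}$ and $\lambda^2$ respectively. Hence $\HH^1(\mathcal G,W)=0$ and $\mathrm{Hom}_{\mathcal G}(\mathcal K,W)=0$, and we conclude by inflation and restriction.
\end{proof}

\begin{proposition}\label{rankone}
If $r_2(\xi_1)\neq0$, then $\dim\Sel=1$.
\end{proposition}

\begin{proof}
By Lemma \ref{count} it suffices to derive a contradiction in Setup \ref{cocycles}. Take $h$ as in Lemma \ref{image}, and let $\Lambda$ be its logarithm on $V$. For $g\in\Omega$ put $\gamma_j=h^{2^j}g$. As $j\to\infty$, the operators $2^{-j}(\gamma_j-1)$ on $V$ tend to $\Lambda$. Also
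\[
z(\gamma_j)=(h^{2^j}-1)(h-1)^{-1}z(h)+h^{2^j}z(g)\longrightarrow z(g),
\]
and similarly $b(\gamma_j)\to b(g)$. By Lemma \ref{bounded},
\[
\langle\Lambda^{-1}z(g),b(g)\rangle=\lim_{j\to\infty}2^j\bigl\langle(\gamma_j-1)^{-1}z(\gamma_j),\,b(\gamma_j)\bigr\rangle=0.
\]
By Lemma \ref{image}, the function $(t,t^*)\mapsto\langle\Lambda^{-1}t,t^*\rangle$ therefore vanishes on an open subgroup of $V\oplus V^*$. This is impossible, since the pairing is non-degenerate.
\end{proof}

\section{Determination of the Image of the Regulator}\label{finalsection}

We now combine the three preceding sections, and then apply the result to Mahler measures.

\subsection{Beilinson's Conjecture Modulo the Kernel}

\begin{theorem}\label{main}
For every elliptic curve $E$ over $\Q$,
\[
\reg(K_2(E)_{\Z})=\reg(K_2(E)_{\val})=\Q\cdot L'(E,0).
\]
Moreover, $\reg$ and $r_2$ have the same kernel $\mathcal R$ on $K_2(E)_{\Z}$, and $r_2$ induces an isomorphism of lines $(K_2(E)_{\Z}/\mathcal R)\otimes\Q_2\cong\HH^1_f(\Q,V)$.
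\end{theorem}

\begin{proof}
Since $\reg(\xi_1)\neq0$, we have $\rH(\xi_1)\neq0$. Proposition \ref{comparison} gives $r_2(\xi_1)\neq0$. Hence $\Sel$ is a line by Proposition \ref{rankone}.

Let $\xi\in K_2(E)_{\val}$, and let $\xi_0$ be the class of Theorem \ref{weak}. By Lemma \ref{examples} and Proposition \ref{local}, both $r_2(\xi)$ and $r_2(\xi_0)$ lie in $\Sel$. So they are linearly dependent over $\Q_2$. By Proposition \ref{comparison}, $\rH(\xi)$ and $\rH(\xi_0)$ are linearly dependent over $\Q$. As $\rH(\xi_0)\neq0$, there is $a\in\Q$ with $\rH(\xi)=a\,\rH(\xi_0)$. Thus $\reg(\xi)=a\,L'(E,0)$. Since $\xi_0\in K_2(E)_{\Z}\subset K_2(E)_{\val}$, this proves the first assertion.

Proposition \ref{comparison} also gives $r_2(\xi)=a\,r_2(\xi_0)$ and $r_2(\xi_0)\neq0$. Together with Lemma \ref{count}, this proves the rest.
\end{proof}

\subsection{Mahler Measures}

The reduction of Boyd's identities to regulators is due to Deninger \cite{Deninger} and Rodriguez Villegas \cite{RV}. We include the short argument.

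\begin{theorem}\label{mahler}
Let $P\in\Z[x^{\pm1},y^{\pm1}]$ be tempered and absolutely irreducible, and suppose that the smooth projective model $C$ of $P=0$ has genus one. Let $E$ be its Jacobian. If $P$ has no zero on the torus $|x|=|y|=1$, then $m(P)\in\Q\cdot L'(E,0)$.
\end{theorem}

\begin{proof}
Let $\Delta\subset C(\C)$ be the closure of $\{|x|=1,\ |y|>1\}$, oriented by $\arg x$. The coefficient of the highest power of $y$ in $P$ has Mahler measure zero, since $P$ is tempered. So Jensen's formula gives
\begin{equation}\label{jensen}
m(P)=-\frac1{2\pi}\int_\Delta\eta(x,y).
\end{equation}
The tame symbols of $\{x,y\}$ are roots of unity. Hence the closed form $\eta(x,y)$ has continuous local primitives at the zeros and poles of $x$ and $y$, and its integral over a cycle depends only on the homology class in $C(\C)$. Since $P$ has no zero on the torus, $\Delta$ is a cycle. Complex conjugation reverses its orientation.

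Let $D$ be a $\Q$-rational divisor on $C$ of degree $n>0$. The map $\varphi:C\to E$ sending $p$ to the class of $np-D$ is finite and defined over $\Q$. Its transfer $\varphi^!:\HH_1(E(\C),\Q)\to\HH_1(C(\C),\Q)$ is an isomorphism commuting with complex conjugation. So $[\Delta]$ is a rational multiple of $\varphi^!\gamma$, where $\gamma$ generates $\HH_1(E(\C),\Z)^-$. Thus $m(P)$ is a rational multiple of $\reg(\varphi_*\{x,y\})$. By Lemma \ref{examples}, $\varphi_*\{x,y\}\in K_2(E)_{\val}$, and Theorem \ref{main} applies.
\end{proof}

For example, Theorem \ref{mahler} applies to $x^3+y^3+1-kxy$ for all integers $|k|>3$, and to $(1+x)(1+y)(x+y)-kxy$ for all integers $|k|>8$.

\begin{corollary}\label{boyd}
Let $P_k=x+x^{-1}+y+y^{-1}+k$ with $k^2\in\Z\setminus\{0,16\}$. Then $m(P_k)$ is a non-zero rational multiple of $L'(E_k,0)$.
\end{corollary}

\begin{proof}
Put $n=k^2$ and
\[
Q(u,v)=(u+2+u^{-1})(v+2+v^{-1})-n.
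\]
Then $P_kP_{-k}=Q(xy,x/y)$. Since $m(P_{-k})=m(P_k)$, we get $m(Q)=2m(P_k)$. The polynomial $Q$ is tempered. Its discriminant with respect to $u$ equals, up to squares, $nX(X^2+(n-8)X+16)$ with $X=-4v$. So $Q$ is absolutely irreducible, and $Q=0$ is birational to $E_k$ over $\Q$.

On the torus, $Q+n$ takes its values in $[0,16]$. If $n<0$ or $n>16$, Theorem \ref{mahler} therefore applies.

Suppose $0<n<16$, and let $\Delta$ be the chain of \eqref{jensen} for $Q$. For $|u|=1$ and $u\neq-1$, the number $v+2+v^{-1}$ is real and positive on the curve. So the boundary points of $\Delta$ have $v=1$, and they are fixed by the involution $\sigma(u,v)=(u,v^{-1})$. As $\sigma^*\eta(u,v)=-\eta(u,v)$, we may replace $\Delta$ in \eqref{jensen} by the cycle $\frac12(\Delta-\sigma_*\Delta)$. Complex conjugation reverses this cycle, and the proof of Theorem \ref{mahler} goes through.

In all cases $\Delta$ contains an arc near $u=-1$. Hence $m(Q)>0$ by Jensen's formula, and the rational factor is non-zero.
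\end{proof}

\end{document}
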